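# Beating the double tree for the bipartite travelling salesman problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the metric bipartite TSP we are given $n$ red and $n$ blue points, and we seek a shortest tour on which the colours alternate. Since the 1990s the best known approximation ratio has been 2, obtained by doubling and shortcutting a degree-constrained spanning tree. We give a randomized $27/14$-approximation algorithm, and show that the subtour relaxation has integrality gap at most $27/14<1.929$. We also give a deterministic algorithm with a constant ratio below 2. Like Deineko and Tiskin, we regard the doubled tree as one member of an exponentially large family of solutions and optimize exactly over that family. Our families are indexed by orientations of the tree, and the main step is the analysis of a random orientation.

## 1. Introduction

Let $V=R\cup B$, where $R$ (red) and $B$ (blue) are disjoint sets of size $n\ge2$. Let $c$ be a rational metric on $V$, with zero distances allowed. Let $E$ be the set of red–blue pairs. A *tour* is a Hamiltonian cycle of $(V,E)$. The **bipartite TSP** asks for a tour of minimum cost, denoted $\mathrm{OPT}$.

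This is the routing problem of a vehicle or robot arm that carries identical objects, one at a time, from red to blue locations. It contains metric TSP: put one red and one blue point at every city. Some authors define $c$ only on $E$ and require $c(r,b)\le c(r,b')+c(r',b')+c(r',b)$. Shortest-path distances extend such a function to a metric, so our results also cover that formulation.

Let $\mathrm{LP}\le\mathrm{OPT}$ be the value of the subtour relaxation
$$
\min\Big\{\sum_{e\in E}c_ex_e:\ x\ge0,\ \ x(\delta(v))=2\ \ (v\in V),\ \ x(\delta(U))\ge2\ \ (\emptyset\ne U\subsetneq V)\Big\}.
$$

### Previous results

Anily and Hassin [1] gave a $5/2$-approximation as a special case of their swapping problem. Chalasani, Motwani and Rao [3, 4] and Frank, Korte, Triesch and Vygen [8] obtained ratio 2. They find a cheapest spanning tree whose blue degrees are at most two, double it, and shortcut. Baltz and Srivastav [2] gave tight examples for the known algorithms, even in the Euclidean case.

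To our knowledge, no ratio below 2 was known for general metrics. Christofides' parity correction does not apply directly, because an Euler tour cannot in general be shortcut to an alternating tour at no extra cost.

### New results

We show that the factor 2 can be beaten.

**Theorem 1.** There is a randomized algorithm for the metric bipartite TSP that runs in expected polynomial time and always returns a tour of cost at most $\frac{27}{14}\mathrm{LP}$. In particular, the subtour relaxation has integrality gap at most $27/14$.

**Theorem 2.** There is a deterministic polynomial-time algorithm that returns a tour of cost at most $(2-10^{-5})\,\mathrm{OPT}$.

### Ideas and credits

Deineko and Tiskin [5] treat a doubled tree as an exponentially large space of tours and compute the best tour in it. They also enlarge this space while keeping it efficiently searchable. Our construction resembles theirs in both respects. Some enlargement is needed, since already for metric TSP the best shortcutting of the doubled minimum spanning tree can have ratio $2-o(1)$ [6].

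Our enlargement is as follows. A walk around a tree traverses every edge once in each direction. For each edge we *keep* one of the two traversals, which guarantees connectivity. The other traversals may be shortcut and reconnected in any way that preserves flow balance. The best way to do this is a minimum-cost flow, whereas [5] uses a dynamic program.

It remains to choose which traversals to keep, that is, to orient the tree. We try two orientations.

* The first comes from parity correction, as in the stacker crane algorithm of Frederickson, Hecht and Kim [9]. It is good when a certain perfect matching inside the tree is light.
* The second is random on the edges outside this matching. It is good when the matching is heavy.

The analysis of the second orientation is the main contribution. It uses a Sauer–Shelah-type induction (Lemma 5), in the spirit of the comparisons between orientations and subgraphs by McDiarmid [11] and Kozma and Moran [10]. It is also related to Eldan and Singh's use of a random linear objective in discrepancy minimization [7].

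## 2. Preliminaries

For an edge set or multiset $F$, let $c(F)$ be its total cost and $\mathrm{odd}(F)$ its set of odd-degree vertices. An *$O$-join* is an edge set $J$ with $\mathrm{odd}(J)=O$. We write $F\sqcup J$ for the union with multiplicities. A directed multigraph is *balanced* if indegree equals outdegree at every vertex. Every multigraph with all degrees even has a balanced orientation. "Connected" always refers to the underlying undirected graph.

We use three classical facts, all of which can be found in [12].

* **(F1)** (Edmonds.) The convex hull of the spanning trees of $(V,E)$ is
$$\{y\ge0:\ y(E)=|V|-1,\ \ y(E[U])\le|U|-1\text{ for }\emptyset\ne U\subsetneq V\}.$$
* **(F2)** (Edmonds' matroid intersection theorem, for the graphic matroid and a partition matroid.) This polytope remains integral after adding the constraints $y(\delta(b))\le2$ for $b\in B$. A cheapest spanning tree satisfying them can be found in polynomial time.
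* **(F3)** (Edmonds and Johnson.) Let $|O|$ be even. If $y\ge0$ satisfies $y(\delta(U))\ge1$ whenever $|U\cap O|$ is odd, then some $O$-join costs at most $\sum_e c_ey_e$. A cheapest $O$-join can be found in polynomial time.

Fix an optimal solution $x$ of the subtour relaxation. We have $x(E)=2n$, and
$$x(E[U])=|U|-\tfrac12x(\delta(U))\le|U|-1\qquad(\emptyset\neq U\subsetneq V).$$
So $(1-\frac1{2n})x$ lies in the polytope of (F2). This has two consequences.

First, there are spanning trees $Q_j\subseteq E$ and coefficients $\lambda_j\ge0$ with
$$
\sum_j\lambda_j=1,\qquad \sum_{j:\,e\in Q_j}\lambda_j\le x_e\quad(e\in E). \tag{1}
$$
These trees are used only in the analysis.

Second, let $T\subseteq E$ be a cheapest spanning tree with all blue degrees at most two. This is the tree used in [3, 4, 8], and it satisfies
$$
c(T)\le\Big(1-\frac1{2n}\Big)\mathrm{LP}. \tag{2}
$$

The blue degrees in $T$ sum to $2n-1$. Hence exactly one blue vertex has degree one, and all other blue vertices have degree two. Root $T$ at the blue vertex of degree one. Every blue vertex then has exactly one child, so the edges from blue vertices to their children form a perfect matching $M$. Put $N=T\setminus M$.

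Finally, let $\mu$ be the minimum cost of a perfect matching in $E$. A tour consists of two perfect matchings, so
$$
\mu\le\min\{c(M),\ \mathrm{OPT}/2\}. \tag{3}
$$

## 3. An enlarged double-tree neighbourhood

**Lemma 3.** Let $H$ be a connected, balanced directed multigraph on $V$ that contains every edge of $M$ directed from red to blue. Then a tour of cost at most $c(H)$ can be found in time polynomial in the size of $H$.

*Proof.* Mark one red-to-blue copy of each edge of $M$, and take a directed Euler circuit of $H$. Let $(r_1,b_1),\dots,(r_n,b_n)$ be the marked arcs in the order in which they are traversed. Replace the part of the circuit between the $i$th and the next marked arc by the edge $b_ir_{i+1}$, with indices modulo $n$. By the triangle inequality the cost does not increase. Since $M$ is a perfect matching, $r_1b_1r_2b_2\dots r_nb_n$ is a tour. ∎

The *imbalance* of a flow at a vertex is its outflow minus its inflow. For $d\in\mathbb R^V$ with coordinate sum zero, let $\|d\|$ be the minimum cost of a nonnegative flow with imbalance $d$ in the complete digraph on $V$. Reversing and adding flows shows that
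$$\|-d\|=\|d\|,\qquad \|d+d'\|\le\|d\|+\|d'\|.$$
If $d$ is integral, an integral optimal flow can be computed in polynomial time. By the triangle inequality, it may be assumed to go directly from vertices with $d_v>0$ to vertices with $d_v<0$.

For $e=rb\in E$, with $r$ red and $b$ blue, put $a_e=\mathbf 1_r-\mathbf 1_b\in\mathbb R^V$. Sending $|y_e|$ units along each edge $e$ in the appropriate direction gives
$$
\Big\|\sum_{e\in E}y_ea_e\Big\|\le\sum_{e\in E}c_e|y_e|\qquad(y\in\mathbb R^E). \tag{4}
$$
Let $p=\mathbf 1_R-\mathbf 1_B$. Since $M$ is a perfect matching and $x$ has degree two at every vertex,
$$
p=\sum_{e\in M}a_e=\sum_{e\in E}\frac{x_e}{2}\,a_e. \tag{5}
$$
The same identity for a cheapest perfect matching, together with (4), gives $\|p\|\le\mu$.

A sign vector $\sigma\in\{-1,1\}^N$ defines an orientation $T_\sigma$ of the tree. The edges of $M$, and the edges $e\in N$ with $\sigma_e=1$, point from red to blue. The other edges point from blue to red. The imbalance of $T_\sigma$ is $p+w_\sigma$, where
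$$w_\sigma=\sum_{e\in N}\sigma_ea_e.$$

A *completion* of $T_\sigma$ is a balanced directed multigraph on $V$ that contains $T_\sigma$. A cheapest completion is obtained by adding an integral minimum-cost flow with imbalance $-(p+w_\sigma)$. Its cost is
$$
\Phi(\sigma)=c(T)+\|p+w_\sigma\|.
$$
By Lemma 3, **for any given $\sigma$ we can find a tour of cost at most $\Phi(\sigma)$ in polynomial time.**

The doubled tree, with each edge traversed in both directions, is a completion of every $T_\sigma$. So $\Phi(\sigma)\le2c(T)$ for all $\sigma$, which recovers the known ratio 2.

## 4. The parity orientation

**Lemma 4.** In polynomial time one can find $\sigma^{\rm par}\in\{-1,1\}^N$ with
$$\Phi(\sigma^{\rm par})\le c(T)+\tfrac12\mathrm{LP}+\mu .$$

*Proof.* Let $J\subseteq E$ be a cheapest $\mathrm{odd}(N)$-join. As in Wolsey's analysis of Christofides' algorithm [14], applying (F3) to $x/2$ gives $c(J)\le\mathrm{LP}/2$.

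All degrees of $N\sqcup J$ are even. Choose a balanced orientation, and let $\sigma^{\rm par}$ and $\tau$ be its signs on $N$ and $J$. Then
$$w_{\sigma^{\rm par}}=-\sum_{e\in J}\tau_ea_e,$$
so $\|w_{\sigma^{\rm par}}\|\le c(J)$ by (4). Therefore $\|p+w_{\sigma^{\rm par}}\|\le\mu+\mathrm{LP}/2$. ∎

This bound alone does not beat 2, because $\mu$ can equal $\mathrm{OPT}/2$.

## 5. The random orientation

By (5), the vector $x/2$ is a flow with imbalance $p$ and cost $\mathrm{LP}/2$. On each edge $e$ it can absorb a perturbation of up to $x_e/2$ in either direction without becoming negative. Averaged over a perturbation and its negative, the extra cost is zero. We show that for random $\sigma$, an expected quarter of the demand $w_\sigma$, measured by edge cost, can be routed for free in this way.

### 5.1 A lemma on random signs

A vector $z\in\{-1,0,1\}^k$ *agrees with* $\sigma\in\{-1,1\}^k$ if $z_i\in\{0,\sigma_i\}$ for all $i$. A family $\mathcal Z\subseteq\{-1,0,1\}^k$ is *full* if every subset of $\{1,\dots,k\}$ is the support of some member of $\mathcal Z$. A full family contains the zero vector, which agrees with every $\sigma$.

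**Lemma 5.** Let $\mathcal Z$ be full and let $c_1,\dots,c_k\ge0$. Define
$$g_{\mathcal Z}(\sigma)=\max\Big\{\sum_i c_i|z_i|:\ z\in\mathcal Z\text{ agrees with }\sigma\Big\}.$$
If $\sigma$ is uniform in $\{-1,1\}^k$, then $\mathbb E\,g_{\mathcal Z}(\sigma)\ge\frac12\sum_ic_i$.

*Proof.* We use induction on $k$. The case $k=0$ is trivial.

For $k\ge1$, take the members of $\mathcal Z$ with $z_k=0$ and delete their last coordinate, obtaining a family $\mathcal Z_0$. Define $\mathcal Z_1$ in the same way from the members with $z_k\neq0$. Both families are full in dimension $k-1$.

Fix $\sigma'\in\{-1,1\}^{k-1}$. A vector attaining $g_{\mathcal Z_1}(\sigma')$ extends to a member of $\mathcal Z$ with some last coordinate $s\in\{-1,1\}$, where $s$ may depend on $\sigma'$. A vector attaining $g_{\mathcal Z_0}(\sigma')$ extends to a member with last coordinate $0$. Hence
$$
g_{\mathcal Z}(\sigma',s)\ge g_{\mathcal Z_1}(\sigma')+c_k,\qquad
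g_{\mathcal Z}(\sigma',-s)\ge g_{\mathcal Z_0}(\sigma').
$$
Whatever the value of $s$, it follows that
$$
\tfrac12\big(g_{\mathcal Z}(\sigma',1)+g_{\mathcal Z}(\sigma',-1)\big)\ge\tfrac12\big(g_{\mathcal Z_0}(\sigma')+g_{\mathcal Z_1}(\sigma')+c_k\big).
$$
Take expectations over $\sigma'$ and apply the induction hypothesis to $\mathcal Z_0$ and $\mathcal Z_1$. ∎

### 5.2 Routing through a spanning tree

Let $Q\subseteq E$ be a spanning tree. Let $\mathcal Z(Q)$ be the set of all $z\in\{-1,0,1\}^N$ for which some $h\in\{-1,0,1\}^E$ with support in $Q$ satisfies
$$
\sum_{e\in N}z_ea_e=\sum_{e\in E}h_ea_e. \tag{6}
$$
In words, the demands described by $z$ can be routed in $Q$ with net flow at most one on each edge.

**Lemma 6.** The family $\mathcal Z(Q)$ is full.

*Proof.* Let $S\subseteq N$. Pair up the vertices of $\mathrm{odd}(S)$, and let $J$ be the symmetric difference of the paths in $Q$ that join the pairs. Then $J\subseteq Q$ is an $\mathrm{odd}(S)$-join, so $S\sqcup J$ has a balanced orientation.

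Let $z$ record the signs of this orientation on $S$, and let $-h$ record its signs on $J$. Set all other coordinates to zero. Balance is exactly equation (6), and the support of $z$ is $S$. ∎

### 5.3 The expected cost

**Lemma 7.** If $\sigma$ is uniform in $\{-1,1\}^N$, then
$$\mathbb E\,\Phi(\sigma)\le c(T)+\tfrac12\mathrm{LP}+\tfrac34c(N).$$

*Proof.* Fix $\sigma$. For each tree $Q_j$ in (1), choose $z^j\in\mathcal Z(Q_j)$ that agrees with $\sigma$ and attains $g_{\mathcal Z(Q_j)}(\sigma)$, using the edge costs as weights. Let $h^j$ be a corresponding vector in (6). Put
$$z=\sum_j\lambda_jz^j,\qquad h=\sum_j\lambda_jh^j,\qquad G(\sigma)=\sum_j\lambda_j\,g_{\mathcal Z(Q_j)}(\sigma).$$

By linearity, $z$ and $h$ satisfy (6). By (1), $|h_e|\le x_e$ for all $e\in E$. Since every $z^j$ agrees with the same $\sigma$, no cancellation occurs in $z$. That is,
$$
0\le\sigma_ez_e\le1\quad(e\in N),\qquad \sum_{e\in N}c_e\sigma_ez_e=G(\sigma).
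$$

Equations (5) and (6) give, for either choice of sign,
$$
p\pm w_\sigma=\sum_{e\in E}\frac{x_e\pm h_e}{2}\,a_e\ \pm\ \sum_{e\in N}\Big(\sigma_e-\frac{z_e}{2}\Big)a_e .
$$
The coefficients in the first sum are nonnegative. In the second sum, $|\sigma_e-z_e/2|=1-\sigma_ez_e/2$. So (4) yields
$$
\|p\pm w_\sigma\|\le\tfrac12\mathrm{LP}\pm\tfrac12\sum_{e\in E}c_eh_e+c(N)-\tfrac12G(\sigma).
$$
Adding the two inequalities eliminates $h$:
$$
\|p+w_\sigma\|+\|p-w_\sigma\|\le\mathrm{LP}+2c(N)-G(\sigma). \tag{7}
$$

Now let $\sigma$ be uniform. Since $w_{-\sigma}=-w_\sigma$, the two terms on the left of (7) have the same expectation. Lemmas 5 and 6 give $\mathbb E\,G(\sigma)\ge c(N)/2$. Hence
$$2\,\mathbb E\|p+w_\sigma\|\le\mathrm{LP}+\tfrac32c(N),$$
which proves the lemma. ∎

## 6. Proof of Theorem 1

One round of the algorithm is as follows.

1. Compute the tree $T=M\cup N$.
2. Compute $\sigma^{\rm par}$ as in Lemma 4, and draw $\sigma^{\rm rand}$ uniformly from $\{-1,1\}^N$.
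3. For each of the two orientations, compute a cheapest completion and convert it to a tour by Lemma 3.
4. Return the cheaper tour.

A round uses one weighted matroid intersection, one minimum-cost join and two minimum-cost flows.

Let $A$ be the cost of the returned tour. By Lemmas 4 and 7, the inequality $\mu\le c(M)$, and (2),
$$
\begin{aligned}
\mathbb E A&\le\tfrac37\,\Phi(\sigma^{\rm par})+\tfrac47\,\mathbb E\,\Phi(\sigma^{\rm rand})\\
&\le c(T)+\tfrac12\mathrm{LP}+\tfrac37c(M)+\tfrac47\cdot\tfrac34\,c(N)\\
&=\tfrac{10}7c(T)+\tfrac12\mathrm{LP}\\
&\le\Big(\frac{27}{14}-\frac5{7n}\Big)\mathrm{LP}.
\end{aligned}
$$
If $\mathrm{LP}=0$, then $A=0$. Otherwise Markov's inequality gives
$$\Pr\Big[A>\tfrac{27}{14}\mathrm{LP}\Big]\le1-\frac{10}{27n}.$$

The value $\mathrm{LP}$ can be computed in polynomial time by the ellipsoid method with minimum-cut separation. We repeat independent rounds until $A\le\frac{27}{14}\mathrm{LP}$. The expected number of rounds is at most $2.7n$. ∎

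The best orientation satisfies a stronger bound, although we do not know how to find it efficiently.

**Proposition 8.** $\min_\sigma\Phi(\sigma)\le\frac74\mathrm{OPT}$.

*Proof.* An optimal tour $C$ is the disjoint union of two $\mathrm{odd}(N)$-joins. Let $J$ be the cheaper one, so $c(J)\le\mathrm{OPT}/2$. A balanced orientation of $N\sqcup J$ gives $\sigma$ with $w_\sigma=\sum_{e\in C}h_ea_e$, where $|h_e|=1$ on $J$ and $h_e=0$ on $C\setminus J$.

Then $p\pm w_\sigma=\sum_{e\in C}(\frac12\pm h_e)a_e$, and (4) gives
$$\|p+w_\sigma\|+\|p-w_\sigma\|\le c(C\setminus J)+2c(J)\le\tfrac32\mathrm{OPT}.$$
So one of $\sigma$ and $-\sigma$ has $\Phi\le c(T)+\frac34\mathrm{OPT}\le\frac74\mathrm{OPT}$. ∎

## 7. Proof of Theorem 2

Lemma 4 already beats 2 unless $\mu$ is very close to $\mathrm{OPT}/2$. In that case an optimal tour has almost zero reduced cost with respect to the matching duals. We use this to replace doubled edges greedily by cheap alternating cycles.

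We need the $(22+\varepsilon)$-approximation for asymmetric TSP by Traub and Vygen [13], in the following form.

* **(F4)** Given a complete digraph with nonnegative arc weights, one can compute in deterministic polynomial time a closed walk through all nodes whose weight is at most 23 times the minimum.

If $\mathrm{OPT}=0$, Lemma 4 gives a tour of cost zero. Otherwise we scale, for the analysis only, so that $\mathrm{OPT}=1$. Put $\eta=10^{-5}$.

### 7.1 Connection costs

For $X\subseteq E$, let $\kappa(X)$ be the minimum cost of a set $Y\subseteq E$ such that $(V,M\cup X\cup Y)$ is connected. This is a minimum spanning tree computation. Define
$$\mathrm{gain}(X'\mid X)=\kappa(X)-\kappa(X\cup X').$$

Let $E_t=\{e\in E:c_e\le t\}$, and let $\mathrm{rk}$ be the rank function of the graphic matroid. By Kruskal's algorithm,
$$\kappa(X)=\int_0^\infty\big(2n-1-\mathrm{rk}(M\cup X\cup E_t)\big)\,dt.$$
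Rank is monotone and submodular. Hence $\mathrm{gain}(X'\mid X)$ is nonnegative, nonincreasing in $X$, and subadditive in $X'$.

Since $\kappa(\emptyset)\le c(N)$, inequalities (2) and (3) give
$$
c(M)+\kappa(\emptyset)\le1,\qquad c(M)+\mu+2\kappa(\emptyset)\le2. \tag{8}
$$

### 7.2 Tours from lists of cycles

Let $P=\{r_ib_i:i\in[n]\}$ be a cheapest perfect matching, and put $\ell_i=c(r_i,b_i)$. Direct $M$ from red to blue and $P$ from blue to red. Add both directions of every edge in a set attaining $\kappa(P)$. Lemma 3 then gives a tour of cost at most
$$
c(M)+\mu+2\kappa(P). \tag{9}
$$

By duality for the assignment problem, we can compute $y\in\mathbb R^V$ such that $y(r)+y(b)\le c(r,b)$ on $E$, with equality on $P$. Define the reduced costs
$$\rho(i,j)=c(b_i,r_j)-y(b_i)-y(r_j)\ge0 .$$
For a simple directed cycle $Z$ on $[n]$, let $E_Z=\{b_ir_j:(i,j)\text{ is an arc of }Z\}$. Then
$$c(E_Z)=\rho(Z)+\sum_{i\text{ on }Z}\ell_i.$$

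Consider a list $Z_1,\dots,Z_q$ of such cycles. Let $X=\bigcup_sE_{Z_s}$, and let $k_i$ be the number of listed cycles through $i$. Form a directed multigraph on $V$ from:

* the edges of $M$, directed from red to blue;
* for each $s$, the edges of $E_{Z_s}$, directed from blue to red;
* for each $i$, one arc $(b_i,r_i)$ if $k_i=0$, and $k_i-1$ copies of $(r_i,b_i)$ otherwise;
* both directions of every edge in a set attaining $\kappa(X)$.

This multigraph is connected and balanced. For every integer $k\ge0$ we have $k+|k-1|=1+2(k-1)^+$. So Lemma 3 gives a tour of cost at most
$$
c(M)+\mu+\sum_s\rho(Z_s)+2\sum_i(k_i-1)^+\ell_i+2\kappa(X). \tag{10}
$$

### 7.3 The algorithm

Start with the empty list and repeat the following steps. Here $X$ belongs to the current list, and $U\subseteq[n]$ is the set of nodes on its cycles.

1. Give each arc $(i,j)$, $i\ne j$, the weight
$$\omega(i,j)=\rho(i,j)+\frac{\ell_j}{150}+2\ell_j\cdot\mathbf 1[j\in U].$$
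2. Compute a closed walk by (F4), and decompose it into simple directed cycles.
3. If one of these cycles $Z$ has $\mathrm{gain}(E_Z\mid X)>\omega(Z)$, append it to the list. Otherwise stop.

An appended cycle has positive gain, so it joins different components of $M\cup X$. Hence at most $n-1$ cycles are appended, and the algorithm runs in polynomial time.

Return the best of three tours: the tour from Lemma 4, the tour (9), and the tour (10) for the final list.

### 7.4 Analysis

Suppose for a contradiction that all three tours cost more than $2-\eta$.

**The first tour.** Lemma 4 gives
$$
\mu>\tfrac12-\eta. \tag{11}
$$

**The second tour.** Comparing (9) with the second inequality in (8) gives $\mathrm{gain}(P\mid\emptyset)<\eta/2$. Also, the first inequality in (8) and $\mu\le\frac12$ show that (9) is at most $\frac32+\kappa(\emptyset)$. Thus
$$
\mathrm{gain}(P\mid\emptyset)<\eta/2,\qquad\kappa(\emptyset)>\tfrac12-\eta. \tag{12}
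$$

**The third tour.** From now on, $X$, $U$, $k_i$ and $\omega$ refer to the final list. Let $\Gamma=\kappa(\emptyset)-\kappa(X)$, the sum of the gains of the appended cycles. Summing the condition in step 3 over these cycles, each with the weights in force when it was appended, gives
$$
\Gamma\ge\sum_s\rho(Z_s)+2\sum_i(k_i-1)^+\ell_i+\frac1{150}\sum_ik_i\ell_i .
$$
By (8), the bound (10) is therefore at most $2+\Gamma-2\Gamma=2-\Gamma$. It follows that
$$
\Gamma<\eta,\qquad\sum_{i\in U}\ell_i\le150\,\Gamma<150\eta. \tag{13}
$$

**The last walk is cheap.** Map each edge $b_ir_j$ of an optimal tour to the arc $(i,j)$. This gives a connected digraph on $[n]$ in which all indegrees and outdegrees equal two. Its total reduced cost is
$$1-2\sum_{v\in V}y(v)=1-2\mu,$$
which is less than $2\eta$ by (11). After deleting loops, an Euler circuit is a closed walk through all nodes. By (3) and (13), its $\omega$-weight is at most
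$$2\eta+\frac{2\mu}{150}+4\sum_{i\in U}\ell_i\le\frac1{150}+602\eta .$$
So the walk computed in the last iteration has weight at most $23\,(1/150+602\eta)<0.3$.

**The last walk has large gain.** Let $W$ be the union of the sets $E_Z$ over the cycles $Z$ of that walk. The walk visits all of $[n]$, so $(V,W\cup P)$ is connected and $\kappa(X\cup W\cup P)=0$. By (12),
$$\kappa(X\cup W)=\mathrm{gain}(P\mid X\cup W)\le\mathrm{gain}(P\mid\emptyset)<\eta/2.$$
By (12) and (13), $\kappa(X)>\frac12-2\eta$. Subadditivity now gives
$$\sum_Z\mathrm{gain}(E_Z\mid X)\ge\mathrm{gain}(W\mid X)>\tfrac12-\tfrac52\eta>0.3>\sum_Z\omega(Z).$$
So some cycle passes the test in step 3, and the algorithm would not have stopped. This contradiction proves Theorem 2. ∎

## 8. What remains open

We do not claim that $27/14$ is tight, and we have not optimized the constant in Theorem 2. Derandomizing Lemma 7 would give a deterministic $27/14$-approximation. Finding an orientation as good as the one in Proposition 8 would give ratio $7/4$. Whether the bipartite TSP admits ratio $3/2$ also remains open.
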